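\documentclass[11pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Main}{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Remark}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bH}{\mathbb H}
\newcommand{\bD}{\mathbb D}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\Al}{\mathsf A}
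\newcommand{\pD}{{}^p\!D}
\newcommand{\pH}{{}^p\!H}
\newcommand{\Xt}{X^{\mathrm{top}}}
\newcommand{\git}{/\!\!/}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Intersection cohomology of symplectic quotients]{Intersection
cohomology of symplectic quotients by compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Kiem and Woolf that the Kirwan map to the
intersection cohomology of a singular symplectic quotient is surjective,
for every compact Lie group. For a connected group acting on a compact
manifold with generically finite stabilizers on the zero level, we
compute the intersection cohomology and its pairing from torus fixed
point data, and identify it with the Weyl anti-invariant part of the
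intersection cohomology of the torus quotient. The ring structure that
Lerman and Tolman found for circle quotients extends to all connected
groups of rank one, but not to the two-torus.
\end{abstract}

\maketitle

\section{Introduction}

Let a compact Lie group $G$ act on a connected symplectic manifold $M$
with a proper moment map $\Phi:M\to\fg^*$. We assume that
$Z:=\Phi\inv(0)$ is not empty and write $X:=Z/G$. All cohomology has real
coefficients. When $0$ is a regular value, $H^*_G(M)$ surjects onto
$H^*(X)$ \cite{Ki1}, the pairing on $H^*(X)$ is a sum of residues at the
fixed points of a maximal torus \cite{Ka,JK}, and $H^*(X)$ can be
recovered from the cohomology of the torus quotient \cite{ES,Br,Ma}.

When $0$ is a singular value, $X$ is a stratified space \cite{SL}, and one
asks for the same statements about its middle perversity intersection
cohomology $IH^*(X)$. For $G=S^1$, Lerman and Tolman \cite{LT} constructed
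a small resolution of $X$ and obtained a surjection
$H^*_{S^1}(M)\to IH^*(X)$, a residue formula for the pairing, and a ring
structure. For general $G$, Kiem and Woolf \cite{KW1,KW2} defined a Kirwan
map $H^*_G(M)\to IH^*(X)$ and conjectured that it is onto
\cite[\S3]{KW1}. They proved this for circle actions and for ``almost
balanced'' actions, and reported that work of Tolman suggested it for
tori. For quotients of projective varieties it is a theorem of Kirwan and
Woolf \cite{Ki2,Wo}. The general case is recorded as open in
\cite{JMW,DRS}.\footnote{The introduction of \cite{Hua} says in passing
that this map is not surjective in general. Theorem~\ref{A} shows
otherwise.}

Explicit descriptions beyond the circle have required a symmetry
condition on the weights of the action. For ``weakly balanced'' actions,
Kiem \cite{Kie} and Kiem and Woolf \cite{KW1} identified $IH^*(X)$ with a
subspace of $H^*_G(Z)$ cut out by degree bounds, and Jeffrey, Kiem, Kirwan
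and Woolf \cite{JKKW} computed the pairing on it in the projective case.
For symmetric algebraic stacks see \cite{MR,He,BDIKP}.

The results of this paper need neither a complex structure nor a
condition on the weights. Let $\pi:EG\times_GZ\to X$ be the projection and
put $\cK:=R\pi_*\R$, so that $\bH^*(X,\cK)=H^*_G(Z)$. A {\bf Kirwan
morphism} is a morphism $\kappa:\cK\to IC_X$ to the intersection complex
which is the identity on $\cH^0=\R$ over the top stratum. The induced map
$\kappa:H^*_G(M)\to H^*_G(Z)\to IH^*(X)$ is a {\bf Kirwan map}. The map of
Kiem and Woolf is of this form.

\begin{Main}\label{A}
Let a compact Lie group $G$ act on a connected symplectic manifold $M$
with a proper moment map, and assume that $Z\neq\emptyset$. Then $\cK$ is a
direct sum of shifted intersection complexes, one of which is $IC_X$.
Kirwan maps exist, and every Kirwan map $H^*_G(M)\to IH^*(X)$ is
surjective.
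\end{Main}

For the remaining theorems we assume:
\begin{equation}\label{star}
\text{$G$ is connected, $M$ is compact, and some point of $Z$ has finite
stabilizer.}
\end{equation}
For a nontrivial circle action, the last condition is the hypothesis of
\cite{LT} that $0$ be interior to $\Phi(M)$. Let $T$ be a maximal torus,
$W$ the Weyl group, $d$ the number of positive roots, and
$\cD\in H^{2d}(BT)$ their product. Let $\Phi_T$ be the moment map of $T$,
and put $Z_T:=\Phi_T\inv(0)$ and $X_T:=Z_T/T$.

\begin{Main}\label{B}
Assume \eqref{star}. All Kirwan maps agree on the subspace
$\Al_G\subset H^*_G(M)$ of allowable classes defined below, and they map
it onto $IH^*(X)$. For $\alpha,\beta\in\Al_G$,
$$
\langle\kappa\alpha,\kappa\beta\rangle=C\,I_G(\alpha\beta),
\qquad
I_G(\alpha):=\sum_F\Res_{\Phi(F)-\epsilon}
\Big(\cD^2\int_F\frac{\alpha|_F}{e_F}\Big).
$$
Thus $IH^*(X)$, with its pairing, is the quotient of $\Al_G$ by the
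radical of the form $C\,I_G(\alpha\beta)$.
\end{Main}

Here $F$ runs over the components of $M^T$, $e_F$ is the equivariant Euler
class of the normal bundle of $F$, and $\epsilon\in\ft^*$ is generic and
sufficiently small. The constant is $C=\pm h/|W|$, where $h$ is the order
of the generic stabilizer on $Z$. The operator $\Res_\zeta$ is the
Jeffrey--Kirwan residue, in the following form \cite{BV}. Let $r=\dim T$,
and fix a finite set $\Delta$ of weights, lying in an open half-space,
which contains up to sign the weights of all these normal bundles.
Consider fractions whose denominators are products of elements of
$\Delta$. The linear functional $\Res_\zeta$ kills homogeneous fractions
of degree other than $-r$, and those whose denominator factors do not span
$\ft^*$. For a basis $w_1,\dots,w_r$ in $\Delta$, it sends
$1/(w_1\cdots w_r)$ to $|\det(w_1,\dots,w_r)|\inv$ if $\zeta$ lies in the
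cone spanned by the $w_i$, and to $0$ otherwise. The determinant is taken
with respect to the weight lattice.

Allowable classes are defined by induction on the rank. A {\bf wall} is a
component $N$ of $M^H$, where $H\subset T$ is a nontrivial subtorus which
is the identity component of the $T$-stabilizer of some point of
$N\cap Z_T$. There are finitely many walls. For each one choose a subtorus
$L$ with $T=H\times L$, and put
$$
c_N:=\tfrac12\codim N-\dim H .
$$
The action of $L$ on $N$ again satisfies \eqref{star}, so we have a map
$$
I_N:=1\otimes I_L:\ H^*_T(N)=H^*(BH)\otimes H^*_L(N)\longrightarrow H^*(BH).
$$

\begin{Definition}
A class $\gamma\in H^*_T(M)$ is {\bf allowable} if
$$
I_N(\gamma|_N\cdot\beta)\in H^{<c_N}(BH)
$$
for every wall $N$ and every allowable $\beta\in H^*_L(N)$. A class
$\alpha\in H^*_G(M)=H^*_T(M)^W$ is {\bf allowable} if $\cD\alpha$ is.
\end{Definition}

The definition is recursive, but it involves only restrictions of classes
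to the $T$-fixed points, the Euler classes there, and the values
$\Phi(F)$. We will see that $\Al_G$ does not depend on the choices. It is
a variant of Kiem's degree bounds, in which only the part of $\gamma|_N$
that is detected by allowable classes on $N$ is constrained.

The next theorem extends that of Ellingsrud--Str{\o}mme and Martin
\cite{ES,Ma} to singular quotients. The closest earlier result that we know
is the appendix of \cite{JMW}, which compares the kernels of the Kirwan
maps of $G$ and $T$ when $0$ is a singular value of $\Phi_T$.

\begin{Main}\label{C}
Assume \eqref{star}. The rule $\kappa(\alpha)\mapsto\kappa_T(\cD\alpha)$,
for $\alpha\in\Al_G$, defines an isomorphism
$$
IH^k(X)\ \cong\ IH^{k+2d}(X_T)^{\mathrm{sgn}}
$$
onto the subspace on which $W$ acts by the sign character. It preserves
the pairings up to a nonzero constant factor.
\end{Main}

For the circle, the formula of \cite{LT} holds for \emph{all} equivariant
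classes, and so it makes $IH^*(X)$ a ring. Let $X^\circ\subset X$ be the
orbifold locus, where the stabilizers are finite. Call a graded ring
structure on $IH^*(X)$ {\bf compatible} if $\langle a,b\rangle$ is a linear
function of $ab$ and the restriction $IH^*(X)\to H^*(X^\circ)$ is
multiplicative.

\begin{Main}\label{D}
\textup{(a)} Assume \eqref{star}, and let $G$ have rank one. Then
$IH^*(X)$ has a compatible ring structure, for which
$\kappa:\Al_G\to IH^*(X)$ extends to a surjective ring homomorphism
defined on $H^*_G(M)$.

\textup{(b)} There is a linear action of the two-torus on $\C\bP^6$,
satisfying \eqref{star}, for which $IH^*(X)$ has no compatible ring
structure.
\end{Main}

Part (b) explains why the formula in Theorem~\ref{B} is restricted to a
subspace.

To prove Theorem~\ref{A} we approximate $\cK$ by the nearby cycles of a
family of orbifold quotients. These form a complex which is locally the
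direct image under a projective morphism, and which carries a global
Lefschetz operator. Deligne's criterion then splits it. Approximation by
proper maps is the method used in algebraic geometry by Meinhardt and
Reineke \cite{MR}, Kinjo \cite{Kin} and Hennecart \cite{He}. The idea of
deducing a global splitting from a local hard Lefschetz theorem appears,
for a symplectic blow-up, in \cite{KW1}. Once $\cK$ is split, we separate
its summands by perverse degree, in the manner of de~Cataldo and
Migliorini \cite{dCM}. For a torus, the summands that must be discarded
are detected on the walls. A dimension count then passes from $T$ to $G$.

\section{Stratified spaces and perverse sheaves}

In this section we fix conventions and collect the facts about sheaves
that we need; see \cite{BBD,GM}. Let $X$ be a compact stratified
pseudomanifold of dimension $2n$. We assume that the strata $i_S:S\to X$
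are connected manifolds of even codimension $2c_S$, and that the top
stratum $\Xt$ is dense and oriented. We work in the bounded below derived
category of sheaves of real vector spaces. A complex is {\bf
constructible} if its cohomology sheaves are local systems of finite rank
on the strata.

We normalize the perverse $t$-structure as follows:
\begin{align*}
A\in\pD^{\le0}&\iff\cH^k(i_S^*A)=0\ \text{ for all $S$ and all }k>c_S,\\
A\in\pD^{\ge0}&\iff\cH^k(i_S^!A)=0\ \text{ for all $S$ and all }k<c_S .
\end{align*}
The intersection complex $IC(S,\cL)$ of a local system $\cL$ on $S$ is
normalized to restrict to $\cL$ in degree $0$ on $S$. Thus
$IC(S,\cL)[-c_S]$ is perverse, and $IC_X=IC(\Xt,\R)$. A morphism
$IC(S,\cL)\to IC(S,\cL')$ is determined by its restriction to $S$. There
are no nonzero morphisms between perverse sheaves of this form that belong
to different strata.

Let $\bD_X$ be the dualizing complex, and put
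$A^\vee:=R\mathcal{H}om(A,\bD_X[-2n])$. On bounded constructible complexes
this duality exchanges $\pD^{\le k}$ and $\pD^{\ge-k}$. The pairing on
$IH^*(X)$ comes from the unique morphism $IC_X\to IC_X^\vee$ which is the
orientation over $\Xt$.

\begin{Definition}
A complex is {\bf split} if it is isomorphic to a direct sum
$\bigoplus_{S,k}IC(S,\cL_{S,k})[-k]$. A complex $A$ satisfies the {\bf
support condition} if $\cH^k(i_S^*A)=0$ whenever $S\ne\Xt$ and $k\ge c_S$.
\end{Definition}

\begin{Lemma}\label{support}
Suppose that $A$ satisfies the support condition, and that
$Q\in\pD^{\ge0}$ vanishes on $\Xt$. Then $\Hom(A,Q)=0$.
\end{Lemma}

\begin{proof}
Let $i$ be the inclusion of $X\smallsetminus\Xt$. Then
$\Hom(A,Q)=\Hom(i^*A,i^!Q)$, with $i^*A\in\pD^{<0}$ and
$i^!Q\in\pD^{\ge0}$.
\end{proof}

The following criterion is standard; compare \cite[\S4]{dCM}. It is local,
and it is inherited by direct summands.

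\begin{Lemma}\label{criterion}
A constructible perverse sheaf $P$ is split if and only if the map
$\cH^{c_S}(i_S^!P)\to\cH^{c_S}(i_S^*P)$ is an isomorphism for every $S$.
\end{Lemma}

\begin{proof}
The condition holds for intersection complexes. Conversely, let $S$ be a
closed stratum and $j$ the inclusion of its complement. The two local
systems in the statement are the largest subobject and the largest
quotient of $P$ supported on $S$. If the map between them is an
isomorphism, they split off. The complement has no subobject or quotient
supported on $S$, so it is $j_{!*}j^*P$. Now use induction on the number
of strata.
\end{proof}

We will quote two theorems.

\begin{Theorem}[Deligne \cite{De}]\label{deligne}
Let $A$ be a bounded complex, $e$ an integer, and $\eta:A\to A[2]$ a
morphism such that $\eta^k:\pH^{e-k}(A)\to\pH^{e+k}(A)$ is an isomorphism
for all $k\ge0$. Then $A\cong\bigoplus_k\pH^k(A)[-k]$.
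\end{Theorem}

\begin{Theorem}[{\cite[\S6.2]{BBD}}]\label{bbd}
Let $f:\tilde X\to X'$ be a projective morphism of irreducible complex
varieties, where $\tilde X$ has finite quotient singularities. Let $\eta$
be the class of an $f$-ample line bundle, and put
$e=\dim_\C\tilde X-\dim_\C X'$. Then each $\pH^k(Rf_*\R)$ is a direct sum
of simple algebraic perverse sheaves, and
$\eta^k:\pH^{e-k}(Rf_*\R)\to\pH^{e+k}(Rf_*\R)$ is an isomorphism for all
$k\ge0$.
\end{Theorem}

\section{Local models for the symplectic quotient}\label{local}

We recall from \cite{SL} the structure of $X$, which we stratify by the
connected components of the orbit type pieces.

Let $z\in Z$ have stabilizer $H$. Use an invariant inner product to write
$\fg^*=\fh^\circ\oplus\fh^*$, where $\fh^\circ$ is the annihilator of
$\fh$. By the Marle--Guillemin--Sternberg normal form, there is a unitary
representation $V$ of $H$ such that a neighborhood of $Gz$ is identified
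with a neighborhood of the zero section in
\begin{equation}\label{model}
G\times_H(\fh^\circ\times V),\qquad \Phi[g,\nu,v]=g\cdot(\nu+\Phi_V(v)).
\end{equation}
Here $\Phi_V$ is the quadratic moment map of $V$. Up to conjugacy, the
pair $(H,V)$ depends only on the stratum of $x=[z]$. Since $X$ is compact,
only finitely many pairs occur.

Near $x$, the space $X$ is therefore $\Phi_V\inv(0)/H$. By the Kempf--Ness
theorem \cite{KN,Sc} this is homeomorphic to the normal irreducible affine
variety $X_V:=V\git H_\C$, and the strata correspond to complex
submanifolds. If $V=V^H\oplus V'$, then $X_V=V^H\times X_{V'}$, and the
stratum through $x$ is $V^H\times\{0\}$. Since $Z$ is connected
\cite{LMTW}, the space $X$ has a single open stratum, and it satisfies the
hypotheses of the previous section.

The stalk of $\cK$ at $x$ is $H^*(BH)$, and the product structure shows
that $\cK$ is constructible. Since $EG$ can be approximated by compact
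manifolds, the formation of $\cK$ commutes with restriction to closed
invariant subsets of $Z$.

Finally, we use the Morse theory of $|\Phi|^2$ in the following form.

\begin{Theorem}[Kirwan \cite{Ki1}; see also \cite{Le,KW1}]\label{kirwan}
The restriction $H^*_G(M)\to H^*_G(Z)$ is onto. For small $\delta>0$, the
restriction $H^*_G(\{|\Phi|<\delta\})\to H^*_G(Z)$ is an isomorphism.
\end{Theorem}

For disconnected $G$ this follows from the connected case by taking
invariants.

\section{The nearby quotients}

In this section we prove Theorem~\ref{A}.

\subsection*{The key idea}

Let $Y$ be a projective $G$-manifold with moment map $\Psi$. For suitable
$Y$ and small $t>0$, the quotient of $M\times Y$ for the moment map
$\Phi+t\Psi$ is an orbifold. In each local model it maps to $X$ by a
projective morphism, but we make no attempt to glue these maps. We let $t$
tend to $0$ and take nearby cycles. The resulting complex is defined on
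all of $X$, and it agrees with each of the local direct images.

\subsection{The construction}

Let $Y$ be embedded in the projective space of a unitary representation of
$G$, with the Fubini--Study form. For $H\subset G$ let $\Psi_H$ be the
$\fh^*$-component of $\Psi$. Semistability in $V\times Y$ refers to $H_\C$
and $\cO_Y(1)$.

\begin{Lemma}\label{Y}
For every $m\ge1$ there is a connected smooth projective $Y$ such that,
for each pair $(H,V)$ of Section~\ref{local}:
\begin{enumerate}
\item $H$ acts with finite stabilizers on
$\{\Phi_V+\Psi_H=0\}\subset V\times Y$;
\item the unstable locus of $V\times Y$ has complex codimension at least
$m$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Embed $G$ in $SU(s)$ with $s\ge2$, and let
$$
Y=\bP\big(\Hom(\C^{s+m-1},\C^s)\big)\times\mathrm{Flag}(\C^s).
$$
Integers $a>0$ and $b_1>\dots>b_s$ define an equivariant very ample line
bundle on $Y$. Suppose that a one-parameter subgroup $\xi$ has weights
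$\xi_1,\dots,\xi_s$ on $\C^s$. Its weight on the dual line bundle at a
fixed point has the form
\begin{equation}\label{weight}
a\,\xi_j+\sum_i b_i\,\xi_{\sigma(i)}
\end{equation}
for some index $j$ and permutation $\sigma$. Up to a universal nonzero
factor, this is the value of $\langle\Psi,\xi\rangle$ at that point.

Require that $a>(s-1)\sum|b_i|$. Consider a point of $Y$ whose first
component is a surjective linear map. At its limit under $\xi$, the index
$j$ in \eqref{weight} satisfies
$\xi_j=\min_i\xi_i\le-\max_i|\xi_i|/(s-1)$, so \eqref{weight} is negative.
By the Hilbert--Mumford criterion, such a point is semistable for
$SL(s,\C)$. Hence all points of $V\times Y$ above it are semistable for
$H_\C$. The maps which are not surjective have codimension $m$. This gives
(2).

The action of $H$ on $V\times Y$ has finitely many orbit types, and they do
not depend on $(a,b)$. For each pair $(H,V)$ and each conjugacy class of
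infinite stabilizers, choose a circle $\xi$ in one of these stabilizers.
For each such $\xi$, and all $j$ and $\sigma$, the expression
\eqref{weight} is a nonzero linear form in $(a,b)$. Choose an integral
point $(a,b)$, in the open cone defined by our inequalities, at which none
of these finitely many forms vanishes. If $\xi$ fixes $(v,y)$, then
$\langle\Phi_V(v),\xi\rangle=0$ and $\langle\Psi(y),\xi\rangle\ne0$. This
gives (1).
\end{proof}

Fix such a $Y$, and put
$$
B:=\{(z,y,t)\in M\times Y\times(0,\infty)\mid\Phi(z)+t\Psi(y)=0\}.
$$
Let $q:EG\times_GB\to M/G\times[0,\infty)$ be the projection, and define
$$
\cA:=(Rq_*\R)|_{X\times\{0\}} .
$$
If we replace $B$ by $M\times Y\times[0,\infty)$, we obtain instead the
direct image $\cK_Y$ of $\R$ under $EG\times_G(Z\times Y)\to X$.
Restriction to $B$ gives a morphism $\rho:\cK_Y\to\cA$. Multiplication by
the equivariant Chern class $\eta$ of $\cO_Y(1)$ gives a morphism
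$\eta:\cA\to\cA[2]$.

\subsection{The local calculation}

For a pair $(H,V)$, let $\tilde X_V$ be the geometric invariant theory
quotient of $V\times Y$ by $H_\C$. There is a projective morphism
$f:\tilde X_V\to X_V$. The Kempf--Ness theorem identifies $\tilde X_V$
with $\{\Phi_V+\Psi_H=0\}/H$; for this version, apply \cite[\S6]{King} to
the product of $V$ and the affine cone over $Y$. By Lemma~\ref{Y}, every
semistable point is stable. So $\tilde X_V$ is irreducible, has finite
quotient singularities, and has complex dimension
\begin{equation}\label{dim}
\dim_\C V+\dim_\C Y-\dim H=\tfrac12\dim M+\dim_\C Y-\dim G .
\end{equation}

\begin{Proposition}\label{nearby}
Let $x\in X$ have local model $(H,V)$. Near $x$ there is an isomorphism
$\cA\cong Rf_*\R$, under which $\eta$ is a positive multiple of the class
of an $f$-ample line bundle. The map $\rho$ is an isomorphism on the
cohomology of the stalks at $x$ in degrees at most $2m-2$.
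\end{Proposition}

\begin{proof}
The definition of $\cA$ is local in $M/G$, so we may assume that $M$ is
the model \eqref{model}. At a point $([1,\nu,v],y,t)$, the
$\fh^\circ$-component of the equation of $B$ determines $\nu$. Hence
$B=G\times_HB_V$, where
$$
B_V=\{(v,y,t)\mid t>0,\ \Phi_V(v)+t\Psi_H(y)=0\}.
$$
Replacing $v$ by $v/\sqrt t$ identifies each slice of $B_V$ with the slice
$t=1$. This rescaling commutes with $H_\C$, so it also acts on
$\tilde X_V$. It follows that $H$ acts on $B_V$ with finite stabilizers,
and that $(v,y,t)\mapsto([v,y],t)$ is a homeomorphism
$$
B/G=B_V/H\longrightarrow\tilde X_V\times(0,\infty).
$$
As the stabilizers are finite, we may replace $EG\times_GB$ by $B/G$ in
the definition of $\cA$. The class $\eta$ is then the class of the
rational line bundle to which $\cO_Y(1)$ descends, and this is $f$-ample.

Let $\Gamma\subset M/G\times[0,\infty)$ consist of the points
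$([\nu,v],t)$ such that $\nu+\Phi_V(v)+t\Psi(y)=0$ for some $y\in Y$. This
set is closed and contains the image of $q$. Let $\phi:V\to X_V$ be the
algebraic quotient map, and define
$$
\psi:\Gamma\to X_V\times[0,\infty),\qquad\psi([\nu,v],t)=(\phi(v),t).
$$
The map $(\phi,\Phi_V)$ is given by homogeneous functions whose only common
zero is $0$, so it is proper. On $\Gamma$, both $\nu$ and $\Phi_V(v)$ are
bounded when $t$ is. Therefore $\psi$ is proper. Over $t=0$ it is the
Kempf--Ness homeomorphism. By proper base change,
$$
\cA=\big(R(\psi q)_*\R\big)|_{t=0}.
$$
But $\psi q$ is the product of $f$ with the inclusion
$(0,\infty)\to[0,\infty)$. Hence $\cA=Rf_*\R$.

Rescaling contracts $X_V$ to $x$. So the stalk of $\cA$ at $x$ has
cohomology $H^*(\tilde X_V)=H^*_H((V\times Y)^{ss})$, and $\rho$ is the
restriction from $H^*_H(Y)=H^*_H(V\times Y)$. The last claim follows from
Lemma~\ref{Y}(2).
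\end{proof}

\subsection{The decomposition}

\begin{Proposition}\label{Asplit}
The complex $\cA$ is split.
\end{Proposition}

\begin{proof}
In the model at $x$ we have $f=\id_{V^H}\times f'$, where
$f':\tilde X_{V'}\to X_{V'}$. So the cohomology sheaves of $\cA$ are
locally constant along the stratum through $x$. As $x$ is arbitrary, $\cA$
is constructible, and it is bounded. The strata are complex submanifolds
in each model, so the perverse cohomology of $\cA$ agrees locally with the
algebraic perverse cohomology of $Rf_*\R$.

By \eqref{dim}, the integer $e=\dim_\C\tilde X_V-n$ does not depend on $x$.
By Theorem~\ref{bbd}, the morphism
$\eta^k:\pH^{e-k}(\cA)\to\pH^{e+k}(\cA)$ is an isomorphism near every
point, and hence is an isomorphism. Theorem~\ref{deligne} now gives
$\cA\cong\bigoplus\pH^k(\cA)[-k]$.

By Theorem~\ref{bbd} for $f'$, each $\pH^k(Rf'_*\R)$ is the sum of a sheaf
supported at the vertex and an intermediate extension from the complement
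of the vertex. So $\pH^k(\cA)$ satisfies the condition of
Lemma~\ref{criterion} at $x$. Hence it is split.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Pull back from $\cK$ to $\cK_Y$, multiply by $\eta^{\dim_\C Y}$, and
integrate over $Y$. The composite is a nonzero multiple of the identity.
So $\cK$ is a retract of $\cK_Y$.

Fix $k$, and take $m$ with $2m-2>k+n$. The cone of $\rho$ has no cohomology
sheaves below degree $2m-2$. Since $c_S\le n$ for all $S$, the cone lies
in $\pD^{>k}$. Therefore
${}^p\tau_{\le k}\cK_Y\cong{}^p\tau_{\le k}\cA$, and
${}^p\tau_{\le k}\cK$ is a retract of a split complex. This has two
consequences. First, $\pH^k(\cK)$ is split, by Lemma~\ref{criterion}.
Second, there is a morphism $\pH^k(\cK)[-k]\to\cK$ which induces the
identity on $\pH^k$.

Take the sum of these morphisms over $k$. Only finitely many summands
contribute in each degree, and the sum is an isomorphism on all perverse
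cohomology sheaves. Thus
\begin{equation}\label{decomp}
\cK\cong\bigoplus_{S,k}IC(S,\cL_{S,k})[-k].
\end{equation}

Restricting to $\Xt$ shows that $\cL_{\Xt,0}=\cH^0(\cK)|_{\Xt}=\R$. So
$IC_X$ is a summand, and the projection onto it is a Kirwan morphism. Let
$\lambda:IC_X\to\cK$ be the inclusion. For any Kirwan morphism $\kappa$,
the endomorphism $\kappa\lambda$ of $IC_X$ is the identity over $\Xt$, and
so it is the identity. Hence $\kappa:H^*_G(Z)\to IH^*(X)$ is onto.
Theorem~\ref{kirwan} completes the proof.
\end{proof}

\begin{Remark}
The same proof works with rational coefficients.
\end{Remark}

\section{The pairing}

From now on we assume \eqref{star}. Then $n=\frac12\dim M-\dim G$, and
over $X^\circ\supset\Xt$ both $\cK$ and $IC_X$ are the constant sheaf. We
group the terms of \eqref{decomp} as
$$
\cK=\cV\oplus\cQ,\qquad\cV=IC_X\oplus\cN .
$$
Here $\cN$ is the sum of the terms with $S\ne\Xt$ and $k<c_S$, and $\cQ$
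is the sum of those with $S\ne\Xt$ and $k\ge c_S$. Thus $\cN\in\pD^{<0}$
and $\cQ\in\pD^{\ge0}$, and $\cV$ is bounded and satisfies the support
condition. Put
$$
P:=\bH^*(X,\cV)\subset H^*_G(Z).
$$
By Lemma~\ref{support}:
\begin{equation}\label{factor}
\text{if $A$ satisfies the support condition, every $A\to\cK$ factors
through $\cV$.}
\end{equation}
In particular $P$ does not depend on the choice of decomposition.

\subsection{Integrals}

\begin{Definition}
An {\bf integral} is a linear functional $\int:H^{2n}_G(Z)\to\R$ such that
$\int\pi^*u=u[X]$ for $u\in H^{2n}(X)$. We extend it by zero to the other
degrees.
\end{Definition}

By Verdier duality, an integral is the same thing as a morphism
$\cK\to\bD_X[-2n]$ whose composite with the unit $\R_X\to\cK$ is the
fundamental class.

\begin{Proposition}\label{pairing}
All Kirwan morphisms agree on $P$ and map it onto $IH^*(X)$. For every
integral and all $\alpha,\beta\in P$, we have
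$\langle\kappa\alpha,\kappa\beta\rangle=\int\alpha\beta$.
\end{Proposition}

\begin{proof}
Since $\Hom(\cN,IC_X)=0$, every Kirwan morphism restricts on $\cV$ to the
projection onto $IC_X$. The cup product and the integral give a morphism
$\cV\otimes\cV\to\cK\to\bD_X[-2n]$, or equivalently a morphism
$$
IC_X\oplus\cN\longrightarrow IC_X^\vee\oplus\cN^\vee .
$$
Since $\cN\in\pD^{<0}$ and $\cN^\vee\in\pD^{>0}$, only the component
$IC_X\to IC_X^\vee$ can be nonzero. This component is the orientation over
$\Xt$, so it is the intersection pairing.
\end{proof}

\begin{Proposition}\label{residue}
For generic and sufficiently small $\epsilon$, the functional $I_G$
factors through $H^*_G(Z)$, and $C\,I_G$ is an integral for
$C=\pm h/|W|$.
\end{Proposition}

\begin{proof}
We may assume that $\epsilon$ is a regular value of both $\Phi$ and
$\Phi_T$. The abelian residue formula of Jeffrey and Kirwan \cite{JK}
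states that, for $\gamma\in H^*_T(M)$,
$$
\int_{\Phi_T\inv(\epsilon)/T}\gamma
=\pm\sum_F\Res_{\Phi(F)-\epsilon}\int_F\frac{\gamma|_F}{e_F},
$$
with a sign that depends only on conventions. The integral on the left is
an orbifold integral, weighted by the inverse order of the generic
stabilizer. As in \cite{Ma}, the submanifold $\Phi\inv(\epsilon)$ is cut
out transversally in $\Phi_T\inv(\epsilon)$ by the $\ft^\circ$-component
of $\Phi$. This is a section of a bundle with Euler class $\pm\cD$. Hence
\begin{equation}\label{geom}
I_G(\alpha)=\pm\int_{\Phi\inv(\epsilon)/T}\cD\alpha .
\end{equation}
For $|\epsilon|<\delta$ the right side depends only on the restriction of
$\alpha$ to $U_\delta=\{|\Phi|<\delta\}$. For small $\delta$, it therefore
depends only on $\alpha|_Z$, by Theorem~\ref{kirwan}.

To find the constant, use \eqref{model} at a point over $\Xt$. There $H$
has order $h$ and acts trivially on $V$, and $\Phi[g,\nu,v]=g\nu$. Let $u$
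be a $2n$-form of integral one, supported in a small ball in $V$. For small
$\delta$, its pullback to the model extends by zero to a closed basic form
on $U_\delta$. On $Z$ this form represents the pullback of the generator
of $H^{2n}(X)$. In the model, $\Phi\inv(\epsilon)=G/H\times V$. So on this
class \eqref{geom} takes the value
$\pm\int_{T\backslash G/H}\cD=\pm|W|/h$.
\end{proof}

\subsection{Torus actions}

Let $G=T$, and let $N\subset M^H$ be a wall, with $T=H\times L$. The
stabilizer in $T$ of a point of $N$ is the product of $H$ with its
stabilizer in $L$. So the quotient $X_N:=(N\cap Z)/L$ is a closed union of
strata of $X$, and these are also its strata as a symplectic quotient of
$N$. Its top stratum $S_N$ satisfies $c_{S_N}=c_N$. We write $\cK_N$,
$\cV_N$ and $P_N$ for the objects attached to the action of $L$ on $N$. We
have
\begin{equation}\label{kunneth}
\cK|_{X_N}=\cK_N\otimes H^*(BH).
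\end{equation}

\begin{Lemma}\label{Q}
There are graded subspaces $B_N\subset H^{\ge c_N}(BH)$ such that
$$
\cQ=\bigoplus_{N}IC_{X_N}\otimes B_N ,
$$
where the sum is over the walls. Over $S_N$, the inclusion of the $N$-th
summand in $\cK$ induces the inclusion $B_N\subset H^*(BH)$ on cohomology
sheaves.
\end{Lemma}

\begin{proof}
Suppose that $\cL_{S,k}\ne0$. Let $H$ be the identity component of the
stabilizer over $S$, and let $N$ be the component of $M^H$ that contains
the preimage of $S$. Either $N$ is a wall, or $N=M$ and $X_N=X$. Let
$O\subset X_N$ be the open set on which the identity component of the
stabilizer is exactly $H$. It contains $S$. It is connected, because it
contains the dense stratum $S_N$.

By \eqref{kunneth}, $\cH^k(\cK)|_O$ is the constant sheaf $H^k(BH)$. Its
direct summand $\cH^0(IC(S,\cL_{S,k}))|_O$ is therefore constant. This
summand is nonzero and is supported in $\overline S$. So $S=S_N$, and
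$\cL_{S,k}$ is a constant subsheaf of $H^k(BH)$.
\end{proof}

\begin{Proposition}\label{torus}
A class $\gamma\in H^*_T(M)$ is allowable if and only if $\gamma|_Z\in P$.
\end{Proposition}

\begin{proof}
We use induction on $\dim T$. If $T$ is trivial, both conditions hold for
all classes.

Let $N$ be a wall. By Proposition~\ref{residue}, a nonzero multiple of
$I_L$ is an integral for the action of $L$ on $N$. Together with the cup
product, it gives a morphism $\cK_N\to\cV_N^\vee$, where the dual is taken
on $X_N$. This morphism is the identity of $\R$ over $S_N$. Using
\eqref{kunneth} and the projection $H^*(BH)\to H^{\ge c_N}(BH)$, we obtain
$$
\theta_N:\cK\longrightarrow\cT_N:=\cV_N^\vee\otimes H^{\ge c_N}(BH),
$$
where $\cT_N$ is extended by zero to $X$. The hypercohomology of
$\cV_N^\vee$ is dual to $P_N$. By induction and Theorem~\ref{kirwan},
$P_N$ consists of the restrictions of the allowable classes on $N$. Hence
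$\gamma$ is allowable if and only if $\theta_N(\gamma|_Z)=0$ for all $N$.

On $X_N$ we have $\cV_N^\vee\in\pD^{\ge0}$. The number $c_S$ for a stratum
$S\subset X_N$ is larger by $c_N$ in $X$ than in $X_N$. So
$\cT_N\in\pD^{\ge0}$ on $X$. By Lemma~\ref{support}, $\theta_N$ vanishes
on $\cV$.

It remains to show that the $\theta_N$ are jointly injective on
$\bH^*(X,\cQ)$. The complex $\cV_N^\vee$ has $IC_{X_N}$ as a summand.
Choose a graded projection $H^{\ge c_N}(BH)\to B_N$. Together these give a
morphism
$$
\sigma_N:\cT_N\longrightarrow IC_{X_N}\otimes B_N\subset\cQ .
$$
Consider the endomorphism $\sum_N\sigma_N\theta_N$ of $\cQ$. On
$$
\pH^j(\cQ)=\bigoplus_NIC_{X_N}[-c_N]\otimes B_N^{\,j+c_N}
$$
its off-diagonal entries vanish, because the strata $S_N$ are distinct.
The $N$-th diagonal entry is the identity over $S_N$, by Lemma~\ref{Q}, so
it is the identity. Hence $\sum\sigma_N\theta_N$ is an automorphism of
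$\cQ$.
\end{proof}

By Theorem~\ref{kirwan}, $\Al_T$ therefore maps onto $P$.
Propositions~\ref{pairing} and~\ref{residue} now give Theorem~\ref{B} for
tori. We also see that $\Al_T$ is independent of all choices.

\section{Passing to the maximal torus}

In this section we prove Theorems~\ref{B} and~\ref{C}. The action of $T$
on $M$ satisfies \eqref{star}, and $X_T$ has dimension $2(n+2d)$. We write
$\cK_T$, $\cV_T$ and $P_T$ for the objects attached to this action. Since
$P_T$ and $\kappa_T|_{P_T}$ are canonical, $\Al_T$ is $W$-stable and
$\kappa_T:\Al_T\to IH^*(X_T)$ is $W$-equivariant. Recall that the
anti-invariant classes in $H^*_T(M)$ are those of the form $\cD\alpha$,
with $\alpha\in H^*_G(M)$ unique \cite{Br}.

Let $j:Z/T\to X_T$ be the closed embedding and $p:Z/T\to X$ the
projection. Put
$$
\cK':=Rp_*j^*\cK_T[2d],\qquad\cE:=Rp_*j^*\cV_T[2d].
$$
Then $\cE$ is a direct summand of $\cK'$; let $\varpi$ be the
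corresponding idempotent. The complex $\cK'[-2d]$ is the direct image of
$\R$ under $EG\times_TZ\to X$, and $EG\times_TZ$ is a $G/T$-bundle over
$EG\times_GZ$. Pulling back and multiplying by $\cD$ gives a morphism
$\iota:\cK\to\cK'$. Integrating over the fiber and dividing by
$\int_{G/T}\cD=\pm|W|$ gives a morphism $\partial:\cK'\to\cK$ with
$\partial\iota=\id$. On cohomology,
$\partial(w\gamma)=\operatorname{sgn}(w)\,\partial\gamma$ for $w\in W$.

\begin{Lemma}\label{count}
The complex $\cE$ satisfies the support condition, and $\varpi$ is the
identity over $\Xt$.
\end{Lemma}

\begin{proof}
Over $\Xt$ the stabilizers in $T$ are finite. At such points
$\cK_T=\R=\cV_T$, which proves the second claim.

Now let $x$ lie in a stratum $S\ne\Xt$. The fiber $p\inv(x)$ is the
quotient by $T$ of a $G$-orbit. It is stratified by finitely many
connected manifolds $\Sigma$ of constant $T$-stabilizer, and each $\Sigma$
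lies in one stratum $S'$ of $X_T$. By proper base change and the long exact
sequences of this stratification, it suffices to show that
\begin{equation}\label{vanish}
\bH^k_c(\Sigma,\cV_T)=0\quad\text{for }k\ge2d+c_S .
\end{equation}
If $S'$ is the top stratum, then $\cV_T|_\Sigma=\R$ and
$\dim\Sigma\le\dim G/T=2d$. Since $c_S\ge1$, this gives \eqref{vanish}.

Otherwise, take $z$ over $\Sigma$, with local model $(H,V)$ for $G$, and
put $A=T\cap H$. As a representation of $H$,
$$
T_zM=\fg/\fh\oplus(\fg/\fh)^*\oplus V .
$$
We have $\dim\Sigma=\dim(\fg/\fh)^A-\dim T/A$ and
$\dim S'=\dim(T_zM)^A-2\dim T/A$, where all dimensions are real. Hence
$$
\dim S'=2\dim\Sigma+\dim V^A\ \ge\ 2\dim\Sigma+\dim V^H=2\dim\Sigma+\dim S .
$$
Since $\dim S'=2(n+2d-c_{S'})$ and $\dim S=2(n-c_S)$, this says that
$$
\dim\Sigma+c_{S'}\le2d+c_S .
$$
The cohomology sheaves of $\cV_T$ vanish on $S'$ in degrees at least
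$c_{S'}$, and \eqref{vanish} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
If $\gamma\in\Al_T$, then $\gamma|_Z$ lies in $\bH^*(X,\cE)$, by
Proposition~\ref{torus}. By Lemma~\ref{count} and \eqref{factor}, it
follows that $\partial(\gamma|_Z)\in P$. Taking $\gamma=\cD\alpha$, we see
that $\alpha|_Z\in P$ for every $\alpha\in\Al_G$.
Propositions~\ref{pairing} and~\ref{residue} then show that the Kirwan
maps agree on $\Al_G$ and that the pairing formula holds.

It remains to prove that $\kappa(\Al_G)=IH^*(X)$. The endomorphism
$\kappa\,\partial\,\varpi\,\iota\,\lambda$ of $IC_X$ is the identity over
$\Xt$, so it is the identity. Let $a\in IH^*(X)$. By
Theorem~\ref{kirwan} we can choose $\alpha\in H^*_G(M)$ with
$\alpha|_Z=\lambda(a)$. We can also choose $\gamma\in H^*_T(M)$ such that
$\gamma|_{Z_T}$ is the $P_T$-component of $\cD\alpha|_{Z_T}$. Then
$\gamma\in\Al_T$ and $\gamma|_Z=\varpi\iota\lambda(a)$, so
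$\kappa\,\partial(\gamma|_Z)=a$. Write
$$
\frac1{|W|}\sum_{w\in W}\operatorname{sgn}(w)\,w\gamma=\cD\alpha'.
$$
The left side is allowable, so $\alpha'\in\Al_G$. Moreover
$\alpha'|_Z=\partial(\cD\alpha'|_Z)=\partial(\gamma|_Z)$. Hence
$\kappa(\alpha')=a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
The space $\cD\Al_G$ is the anti-invariant part of $\Al_T$. So
$\alpha\mapsto\kappa_T(\cD\alpha)$ maps $\Al_G$ onto
$IH^*(X_T)^{\mathrm{sgn}}$. The pairing on this subspace is nondegenerate,
because $W$ preserves the orientation of $X_T$ and hence the pairing. Since
$I_G(\alpha\beta)=I_T(\cD\alpha\cdot\cD\beta)$, Theorem~\ref{B} shows that
$\langle\kappa\alpha,\kappa\beta\rangle$ and
$\langle\kappa_T(\cD\alpha),\kappa_T(\cD\beta)\rangle$ are both nonzero
constant multiples of $I_G(\alpha\beta)$. Therefore the two surjections
from $\Al_G$ have the same kernel, namely the radical of this form.
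\end{proof}

\begin{Remark}
Theorem~\ref{C} is false without the assumption on stabilizers, already
for $G=SU(2)$ acting on a point.
\end{Remark}

\section{The ring structure}

\subsection{Groups of rank one}

Let $T=S^1$, and write $H^*(BT)=\R[t]$. The walls are the components $F$
of $M^T$ on which $\Phi_T=0$. Let $e^\pm\in H^*(F)[t]$ be the Euler classes
of the parts of the normal bundle on which the Hessian of $\Phi_T$ is
positive and negative, and let $n_\pm$ be their complex ranks. Then
$c_F=n_++n_--1$. By Poincar\'e duality on $F$, a class $\gamma$ is
allowable exactly when $2\deg_t(\gamma|_F)<c_F$ for every wall.

For each wall put $f_F:=a\,e^-+b\,e^+$, where
$$
(a,b)=(1,0),\quad(0,1),\quad((-1)^{n_+},1)
$$
according as $n_-<n_+$, $n_->n_+$, or $n_-=n_+$. Then $f_F$ is a polynomial
in $t$ of degree $\min(n_+,n_-)$, whose leading coefficient is a nonzero
real number. Put $\chi_F:=a\,e^-/f_F\in H^*(F)[t\inv]$, and define
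$$
R(\gamma):=\Res_0\Big(\sum_{\Phi_T(F)>0}\int_F\frac{\gamma|_F}{e_F}
+\sum_{\Phi_T(F)=0}\int_F\frac{\chi_F\,\gamma|_F}{e_F}\Big),
$$
where $\Res_0$ is the coefficient of $t\inv$. This is a functional of the
kind used in \cite{LT}, except at walls with $n_+=n_-$. There we have
replaced the choice of a side by a symmetric weight.

\begin{proof}[Proof of Theorem~\ref{D}(a)]
Let $\gamma$ and $\gamma'$ be allowable. On a wall, $\gamma\gamma'$ has
degree at most $c_F-1$ in $t$, while $e_F$ has degree $c_F+1$. So the
walls contribute nothing to $R(\gamma\gamma')$ or to $I_T(\gamma\gamma')$.
Taking $\Delta$ to consist of positive weights, we get
$R(\gamma\gamma')=I_T(\gamma\gamma')$.

Let $J$ be the space of classes $u\in H^*_T(M)$ which vanish on
$Z_T\smallsetminus M^T$ and satisfy $R(u\gamma)=0$ for all $\gamma$. We
claim that
\begin{equation}\label{sum}
H^*_T(M)=\Al_T+J .
\end{equation}
Fix a wall $F$ and a class $\zeta\in H^*_T(F)$. For small $\delta$, the
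upward flow from $F$ sweeps out a closed invariant submanifold of
$\{\Phi_T<\delta\}$, whose normal bundle has Euler class $e^-$. Push
$\zeta$ forward from this submanifold. The result extends to $M$, because
$\Phi_T$ is equivariantly perfect \cite{Ki1}. We obtain a class $u_-$ which
restricts to $e^-\zeta$ on $F$ and vanishes on
$\{\Phi_T\le0\}\smallsetminus F$. In the same way we obtain a class $u_+$
which restricts to $e^+\zeta$ on $F$ and vanishes on
$\{\Phi_T\ge0\}\smallsetminus F$.

By the localization theorem, the residues of any class over all the
components of $M^T$ add up to zero. Hence
$$
R(u_-\gamma)=\Res_0\int_F\frac{(\chi_F-1)\,\zeta\gamma}{e^+},\qquad
R(u_+\gamma)=\Res_0\int_F\frac{\chi_F\,\zeta\gamma}{e^-}.
$$
Since $1-\chi_F=b\,e^+/f_F$, the class $au_-+bu_+$ lies in $J$. It
restricts to $f_F\zeta$ on $F$ and to zero on the other walls. Dividing by
$f_F$ with remainder, we can therefore change any class by an element of
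$J$ so that its degree in $t$ on each wall is less than $\min(n_+,n_-)$.
Such a class is allowable. This proves \eqref{sum}.

If $G\ne T$, the nontrivial element $w\in W$ changes the signs of $t$ and
$\Phi_T$. It satisfies $w^*e^\pm_{wF}=e^\mp_F$, and so
$w^*\chi_{wF}=1-\chi_F$. As the residues add up to zero, $R$ is
$W$-invariant. Hence $J$ is $W$-stable.

Taking anti-invariant parts in \eqref{sum}, we can now write every
$\alpha\in H^*_G(M)$ as $\alpha'+\alpha''$, with $\alpha'\in\Al_G$ and
$\cD\alpha''\in J$. By Theorem~\ref{B},
$$
\langle\kappa\alpha',\kappa\beta'\rangle=C\,R(\cD^2\alpha\beta).
$$
So $\kappa(\alpha):=\kappa(\alpha')$ is well defined, and its kernel is the
radical of the form $R(\cD^2\alpha\beta)$. This radical is an ideal. In the
quotient ring, the pairing is a linear function of the product.

Finally, $\cD\alpha''$ vanishes on the preimage of $X^\circ$ in $Z$, and so
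does $\alpha''=\partial(\cD\alpha'')$. Hence $\kappa(\alpha)|_{X^\circ}$ is
the ordinary restriction of $\alpha$, which is multiplicative in $\alpha$.
\end{proof}

\subsection{A two-torus}

\begin{proof}[Proof of Theorem~\ref{D}(b)]
Let $T=\{(s_1,s_2,s_3)\in U(1)^3\mid s_1s_2s_3=1\}$ act on
$\bP(\C\oplus\C^2\oplus\C^2\oplus\C^2)$ by
$$
[z_0:z_1:z_2:z_3]\mapsto[z_0:s_1z_1:s_2z_2:s_3z_3].
$$
Then $Z=\{|z_1|=|z_2|=|z_3|\}$, and the stabilizers on $Z$ are finite
except at $[1:0:0:0]$. The invariant polynomials are generated by $z_0$ and
the entries of $z_1\otimes z_2\otimes z_3$. So $X$ is the projective cone
over the Segre variety $(\C\bP^1)^3$, and $X^\circ$ is the complement of
the vertex. This is the total space of $\cO(1,1,1)$, and
$$
H^*(X^\circ)=\R[x_1,x_2,x_3]/(x_1^2,x_2^2,x_3^2).
$$

Since the singularity is isolated, restriction identifies $IH^k(X)$ with
$H^k(X^\circ)$ for $k<4$. It identifies $IH^4(X)$ with the image of
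$H^4_c(X^\circ)\to H^4(X^\circ)$. By the Thom isomorphism, the latter map
is multiplication by $x_1+x_2+x_3$ from $H^2$ to $H^4$, which is
bijective. So restriction is an isomorphism in all degrees up to $4$.

Suppose that $IH^*(X)$ has a compatible ring structure. Then the $x_i$ lift
to commuting elements of $IH^2(X)$ with square zero, and $x_1x_2$,
$x_2x_3$, $x_1x_3$ form a basis of $IH^4(X)$. The product of any two of
these basis elements contains a square, so it is zero. Hence the pairing
vanishes on $IH^4(X)$, which contradicts Poincar\'e duality.
\end{proof}

\begin{Remark}
Every compact group $G$ of rank at least two contains such a torus $T$.
The induced Hamiltonian $G$-manifold $G\times_T(\ft^\circ\times\C\bP^6)$
has a proper moment map, and it has the same $X$ and $X^\circ$. So the
obstruction occurs for every such group.
\end{Remark}

\end{document}
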